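# LOCAL UNIFORMIZATION OF G-RINGS WITH ARBITRARILY SMALL WILD RAMIFICATION

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

Let $(A,\mathfrak m)$ be a Noetherian local domain with quotient field $K$, and let $v:K^\times\to\mathbb R$ be a valuation dominating $A$. Suppose that $v$ has been extended to a finite extension $K'$ of $K$. A *regular model* of $K'$ is a regular local ring with quotient field $K'$, essentially of finite type over $A$ and dominated by $v$. When $K'/K$ is separable, its wild ramification is measured by the logarithmic different
$$
\delta(K'/K):=\inf_{x\ne0}\ \big(v(\mathrm{Tr}\,x)-v(x)\big)\ \geq 0, \tag{0.1}
$$
where $\mathrm{Tr}$ is the trace between the completed fields. This number vanishes for tame extensions. If the value group is dense, then $\delta<\varepsilon$ means that some integral element has a trace of value less than $\varepsilon$.

Theorem **IV.2** below states that, **if $A$ is a G-ring, then for every $\varepsilon>0$ some finite separable extension $K'$ with $\delta(K'/K)<\varepsilon$ has a regular model.** Any given finite set of nonzero elements of $A$ can be made monomial on this model. The dimension, the characteristic and the residue field are arbitrary. In particular, the theorem covers the local rings of all arithmetical schemes.

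Zariski's local uniformization problem asks for a regular model with $K'=K$. It reduces to real valuations [NS]. It is solved in residue characteristic zero [Z], [H], and in dimension three by Cossart and Piltant [CP2], using the characteristic polyhedra of [CP1]. For varieties over perfect fields, Perry and Schreieder [PS] sketch a proof of resolution in large characteristic. They also report an anonymous formalized proof for every positive characteristic, which we have not examined and do not use. To our knowledge the problem is open in mixed characteristic from dimension four on.

Regular models are known to exist after *some* finite extension. This is due to de Jong [dJ] and Knaf–Kuhlmann [KK] in the algebraic case, and to Gabber [ILO] for quasi-excellent rings. The degree can be taken prime to a given invertible prime [ILO], and in the algebraic case a power of $p$ [T2]. Over a field, the extension can be taken purely inseparable [T1].

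These refinements remove the tame part of the extension and give no bound on the wild part. Extracting a single $p$-th root can already contribute $v(p)$ to (0.1), and an inseparable extension has zero trace. Theorem **IV.2** makes the wild part as small as one wishes. It follows that one can uniformize while keeping, up to $\varepsilon$, the wild ramification of all extensions of $K$ (corollary **IV.3**). We do not obtain $K'=K$, nor $\delta=0$, so Zariski's problem itself is not solved here.

The proof is an induction on the transcendence defect. We enlarge the ground field by generic approximations to one coordinate and take an ultraproduct. The resulting valuation has an infinite, a real and an infinitesimal layer. The first layer is smooth, and the second has smaller transcendence defect. In the third we may use any finite extension at all, because it lifts to an extension with small different. The G-ring assumption enters only at the end, to come back from the completion, as it does in [CP1].

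Several ideas are borrowed.

- The decomposition of an ultraproduct into layers comes from the model theory of valued fields; see [AK], [JK].
- Our charts are a valuative form of Kato's log regularity [Ka], close to Teissier's toric presentations [Te].
- Lemma **II.4** is a version of the usual argument for composite valuations [Z], [NS].
- Proposition **II.8** follows [KK], and the use of Artin approximation follows Gabber [ILO].

## I DIFFERENTS AND DEFECTLESS FIELDS

This section collects the valuation theory we need. We write $\mathcal O_F$, $\Gamma_F$, $\kappa_F$ and $F^h$ for the valuation ring, value group, residue field and henselization of a valued field $F$. A valuation is *real* if $\Gamma_F\subseteq\mathbb R$, and $\hat F$ is then the completion. A *Gauss variable* over $F$ is an element of value zero whose residue is transcendental over $\kappa_F$.

If $\theta\neq0$ is a simple root of $g=\sum g_jX^j$, we put
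$$
\mathrm{cost}(g,\theta):=v(\theta g'(\theta))-\min_j v(g_j\theta^j)\ \geq0 .
$$

**I.1 LEMMA.** *For finite separable extensions of real valued fields, the following holds.*

*(a) $\delta(M/K)=\delta(M/L)+\delta(L/K)$.*

*(b) $\delta(K(\theta)/K)\leq\mathrm{cost}(g,\theta)$ for $g\in K[X]$ as above.*

*Proof.* We may assume that the fields are complete. In (a), the inequality $\geq$ is clear. If $x\in M$ and $y\in L$ nearly attain the two infima on the right, then $xy/\mathrm{Tr}_{M/L}x$ nearly attains their sum.

For (b), write $g=hh_1$, where $h$ is the minimal polynomial of $\theta$, of degree $d$. The function $w(P):=\min v(P_j\theta^j)$ is a valuation on $K[X]$. We have $w(h)=d\,v(\theta)$ and $v(h_1(\theta))\geq w(h_1)$. Hence $\mathrm{cost}(g,\theta)\geq-v(\theta^{d-1}/h'(\theta))$. By Euler's formula, $\theta^{d-1}/h'(\theta)$ has trace $1$. $\square$

**I.2 LEMMA.** *Let $L/K$ be an extension of nontrivially real valued fields. Let $U,Z\in L$ be Gauss variables over $K$ such that $L$ is finite and separable over both $K(U)$ and $K(Z)$. Then*
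$$
\delta(L/K(Z))=\delta(L/K(U))+v(dZ/dU).
$$

*Proof.* By **I.1**(a), we may assume that $L=K(U,Z)$. Let $F(U,Z)=0$ be the irreducible equation, scaled to have coefficients in $\mathcal O_K$, one of them a unit. Fix $\pi\in K^\times$ of positive value. Let $B$ be the $\pi$-adic completion of the local ring of $\mathcal O_K[U,Z]$ at the center of $v$.

Let $\mathcal O$ be the completed valuation ring of $K(U)$. By Hensel's lemma, $F=F_1F_2$ in $\mathcal O[Z]$, where $F_1$ is monic, $B=\mathcal O[Z]/(F_1)$, and $F_2$ is a unit of $B$. By Euler's formula, the dual of $B$ for the trace to $\mathcal O$ is $(\partial F/\partial Z)^{-1}B$.

The field $\hat L$ is a factor of $B[1/\pi]$. Its inverse different over $\mathcal O$ is therefore
$$
(\partial F/\partial Z)^{-1}\mathfrak c,\qquad \mathfrak c:=\{x\in\hat L:\ x\mathcal O_{\hat L}\subseteq B\}.
$$
By symmetry, the inverse different over $K(Z)$ is $(\partial F/\partial U)^{-1}\mathfrak c$.

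Finally, the inverse different is $\{v\geq-\delta\}$ if $\Gamma_K$ is dense. If $\Gamma_K$ has a least positive element $\gamma$, it is $\{v>-\delta-\gamma\}$, and then $\delta\in\Gamma_L$. The formula follows in both cases. $\square$

A valued field $F$ is *defectless* if every finite extension of $F^h$ has degree $ef$. Equivalently, every such extension has an *orthogonal basis* $(e_i)$, meaning that $v(\sum c_ie_i)=\min v(c_ie_i)$ for all $c_i\in F^h$.

The *transcendence defect* of an extension $F/k$ of finite transcendence degree is
$$
s(F/k):=\mathrm{tr.deg}(F/k)-\dim_{\mathbb Q}(\Gamma_F/\Gamma_k)\otimes\mathbb Q-\mathrm{tr.deg}(\kappa_F/\kappa_k)\ \geq0 .
$$
It is additive in towers. The extension is called *Abhyankar* if $s(F/k)=0$.

**I.3 PROPOSITION (Kuhlmann).** *The following holds for valuations of any rank.*

*(a) A finitely generated Abhyankar extension of a defectless field is defectless* ([K1] theorem 1.1).

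*(b) Let $F/E$ be a finitely generated immediate extension of transcendence degree one, with $E$ algebraically closed. Then $F\subseteq E(y)^h$ for some $y\in F^h$* ([K2] theorem 1.3).

We also use the standard description of the henselization. Every finite subset of $F^h$ lies in a subfield $F(\theta)\subseteq F^h$ such that
$$
g(\theta)=0,\qquad g\in\mathcal O_F[X]\ \text{monic},\qquad v(\theta)=v(g'(\theta))=0 . \tag{1.1}
$$
The ring $\mathcal O_{F(\theta)}$ is then a localization of $\mathcal O_F[\theta]$.

**I.4 LEMMA.** *The class of henselian defectless fields is stable under ultraproducts. If $(F,v)$ belongs to it and $w$ is a coarsening of $v$, then so do $(F,w)$ and the residue field of $w$ with its induced valuation $\bar v$.*

*Proof.* These facts are standard for the henselian property. A finite extension of an ultraproduct is an ultraproduct of extensions of the same degree, so it inherits an orthogonal basis.

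For a finite extension $L/F$ we have
$$
[L:F]\geq e_wf_w\geq e_we_{\bar v}f_{\bar v}=e_vf_v,
$$
so equality holds throughout. It remains to note that every finite extension of the residue field of $w$ comes from some $L$. $\square$

## II CHARTS

In this section $k$ is a nontrivially valued field of any rank, with residue field $\kappa$.

A *pair* over $k$ is a finitely generated $k$-algebra $A$, together with a prime $\mathfrak p$ and a valuation $v$ on the residue field $\lambda$ of $\mathfrak p$ which extends that of $k$. We call $\mathfrak p$ the *support*. We view $v$ as a function on $A$, with value $\infty$ on $\mathfrak p$. We put
$$
\mathrm{ed}(A,\mathfrak p):=\mathrm{emb.dim}\,A_{\mathfrak p}+\mathrm{tr.deg}(\lambda/k).
$$
The letter $\Sigma$ will always denote a finite subset of $A\setminus\mathfrak p$.

**II.1 DEFINITION.** *A chart is a family $f=(f_1,\dots,f_N)$ in $A\setminus\mathfrak p$ such that the ring $A_f:=A[1/f_1\cdots f_N]$ equals $k[f^{\pm1}]$. We attach to it:*

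*(i) the subgroup $G_f\subseteq A_f^\times$ generated by $k^\times$ and the $f_j$, and the rational rank $r(f)$ of $v(G_f)/\Gamma_k$;*

*(ii) the subring $S_f\subseteq A_f$ spanned by the $g\in G_f$ with $v(g)\geq0$, and its ideal $I_f$ spanned by those with $v(g)>0$;*

*(iii) the $\kappa$-algebra $\bar A_f:=S_f/I_f$, the kernel $\mathfrak q$ of $\bar A_f\to\kappa_\lambda$, and the integer*
$$
e(f):=r(f)+\mathrm{ed}(\bar A_f,\mathfrak q).
$$

Our aim is to find charts with $e(f)\leq\dim A$. These will give regular local rings in section IV.

The number $e(f)$ can be computed as follows. Let
$$
\Lambda:=\{\alpha\in\mathbb Z^N:\ v(f^\alpha)\in\Gamma_k\}.
$$
Choose a basis $(\alpha_l)$ of $\Lambda$, and $c_l\in k$ such that $z_l:=f^{\alpha_l}/c_l$ has value zero. We call the $z_l$ the *basic units* of $f$. They give a surjection $\kappa[Z^{\pm1}]\to\bar A_f$. Its kernel consists of the *relations*, that is, the reductions of those $F\in\mathcal O_k[Z^{\pm1}]$ with $F(z)\in I_f$.

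Let $\mathfrak n$ be the preimage of $\mathfrak q$. Let $c(f)$ be the largest number of relations forming part of a regular system of parameters (r.s.p.) of $\kappa[Z^{\pm1}]_{\mathfrak n}$. Since $\Lambda$ has rank $N-r(f)$, we have
$$
e(f)=N-c(f). \tag{2.1}
$$

Suppose that $v$ is extended in any way to $A[T^{\pm1}]$. Then $(f,T)$ is a chart, and $\Lambda$ is a direct summand of its lattice. Independent relations therefore remain independent, and
$$
e(f,T)\leq e(f)+1. \tag{2.2}
$$

**II.2 DEFINITION.** *A step replaces a pair $A$ with one of the following algebras, equipped with an extension of $v$:*

*(a) $A[1/h]$, where $h\notin\mathfrak p$;*

*(b) $A[U^{\pm1}]$, where $U$ is a Gauss variable over $\lambda$;*

*(c) $A[X^{\pm1}]/(g)$, where the class $\theta$ of $X$ satisfies $v(g'(\theta))\neq\infty$;*

*(d) $A[X^{\pm1}]/(X^p-a)$, where $p=\mathrm{char}\,k>0$.*

*An enlargement is a finite sequence of steps (a), (b), (c). Its cost is the sum of the terms $\mathrm{cost}(g,\theta)$ over its steps (c). A chart of an enlargement is required to contain the Gauss variables of its steps (b).*

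*An alteration is a finite sequence of steps (a), (c), (d).*

Localizations (a) will often be made without mention. Steps lift from $A/\mathfrak a$ to $A$ when $\mathfrak a\subseteq\mathfrak p$. They can also be base changed along a map of pairs, by amalgamating the valuations. Neither operation changes the cost.

If $A$ is a domain and $\mathfrak p=0$, then every finite valued extension of $\lambda$ is the quotient field of an alteration which is a domain.

**II.3 LEMMA.** *Let $\mathfrak a=(y_1,\dots,y_t)\subseteq\mathfrak p$, and let $\bar f$ be a chart of $A/\mathfrak a$ containing the image of $\Sigma$. Then $A$ has a chart containing $\Sigma$ with $e\leq e(\bar f)+t$.*

*Proof.* Lift $\bar f$ to a family containing $\Sigma$. Add elements of $1+\mathfrak a$ until it becomes a chart $f$ of $A$.

The ring $\bar A_f$ maps onto the corresponding ring $\bar B$ for $\bar f$. The kernel is generated by the classes of finitely many elements of $S_f$ of the form $\sum\rho_iy_i$, with $\rho_i\in k[f^{\pm1}]$. Choose $b\in G_f$ such that all the products $b\rho_i$ lie in $I_f$. Put $u_i:=y_i/b$ and add the elements $1+u_i$ to the chart.

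The rank $r$ is unchanged. In the new ring $\bar A$, the elements $\sum(b\rho_i)u_i$ vanish. So this ring is a quotient of a localization of $\bar B[u_1,\dots,u_t]$. $\square$

Now let $w$ be a coarsening of $v$. Let $k_w$ be the residue field of $(k,w)$, and assume that its induced valuation $\bar v$ is nontrivial. If $f$ is a chart for $w$, then $(\bar A_f,\mathfrak q,\bar v)$ is a pair over $k_w$.

**II.4 LEMMA.** *Let $f$ be a chart for $w$, of rank $r_w(f)$. Let $B\to\bar A_f$ be a surjection of finitely generated $k_w$-algebras, and regard $B$ as a pair. Let $B'$ be an enlargement or an alteration of $B$, with a chart $h$ containing preimages of the basic units of $f$.*

*Then $(A,v)$ has an enlargement with a chart containing $f$ such that*
$$
e\leq r_w(f)+e(h).
$$
*Steps (a), (b), (c) of $B'$ give steps of the same type and cost. A step (d) gives a step (c) whose cost has image $w(c)$ in the value group of $w$. Here $c\in k$ is any element, assumed to exist, with $0<w(c)<w(p)$.*

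*Proof.* Assume $A=A_f$. Write $S$ and $I$ for the ring and the ideal attached to $f$ and $w$.

We lift the steps one at a time. At each stage we have an enlargement $A'$, a subring $S'$ which is integral for $w$, and a map $B'\to S'/IS'$ compatible with $\bar v$.

In steps (a) and (c), lift the element or the polynomial to $S'$. In step (b), take a Gauss variable for $v$. In step (d), lift $a$ and use the polynomial $X^p-cX-a$. In cases (c) and (d), the given residual root lifts to a root $\theta$, and $v$ can be extended so as to induce the given residual valuation. The costs are as stated, because in case (d) we have $w(\theta)=0$ and $w(p\theta^{p-1}-c)=w(c)$.

At the end, $A'=A[a_1,\dots,a_m]$ and $S'=S[a_1,\dots,a_m]$, where the $a_l$ lift elements $\bar a_l\in B'$. Choose $b\in G_h$ such that $b\bar a_l\in I_h$ for all $l$. Add the elements $1+b\bar a_l$ to $h$. This does not increase $e(h)$.

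Lift $h$ to a family $\tilde h$, with the following choices. The basic units of $f$ and the Gauss variables are lifted to themselves. The element $1+b\bar a_l$ is lifted to $1+\tilde ba_l$, where $\tilde b$ is the corresponding monomial in $\tilde h$. Then $f':=(f,\tilde h)$ is a chart for $v$, and $S'[\tilde h^{-1}]=S[\tilde h^{\pm1}]$. Since $w(\tilde h)=0$, it follows that
$$
I\,S'[\tilde h^{-1}]\subseteq I_{f'} . \tag{2.3}
$$

Every element of $G_{f'}$ with $w=0$ has the form $c'\tilde h^\alpha$ with $c'\in k$. Hence $r(f')=r_w(f)+r(h)$, and $\bar A'_{f'}$ is generated by the lifts of the basic units of $h$ and their inverses. By (2.3), every relation of $h$ holds in $\bar A'_{f'}$. So this ring is a quotient of $\bar B'_h$. $\square$

**II.5 LEMMA.** *Let $A_i=k_i[X]/(F_i)$, $i\in\mathbb N$, be pairs over valued fields of the same residue characteristic, with presentations of bounded size and degree. Let $A^*=k^*[X]/(F)$ be the induced pair over an ultraproduct $k^*$ of the $k_i$.*

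*An enlargement of $A^*$ with a chart $f$ induces, for almost all $i$, an enlargement of $A_i$ with a chart $f^{(i)}$ such that $e(f^{(i)})\leq e(f)$. Its steps have the same types. The cost of the first enlargement is the class of the sequence of costs.*

*Proof.* The steps, the chart and the identities between them involve finitely many elements of $k^*$. So they define corresponding data for almost all $i$.

To define the valuations, embed the residue field of the support in an ultraproduct of algebraically closed valued fields $\Omega_i\supseteq\lambda_i$. For a step (b), enlarge each $\Omega_i$ by a Gauss variable. For a step (c), the valued embedding extends, because the ultraproduct is algebraically closed.

It remains to prove that $c(f^{(i)})\geq c(f)$. For almost all $i$ we have $\Lambda\subseteq\Lambda_i$. The torsion subgroup of $\mathbb Z^N/\Lambda$ is finite, and each of its nonzero classes lies outside $\Lambda_i$ for almost all $i$. So $\Lambda$ is a direct summand of $\Lambda_i$. It is therefore enough to show that independent relations $\bar F_1,\dots,\bar F_c\in\kappa^*[Z^{\pm1}]$ remain independent in $\kappa_i[Z^{\pm1}]$.

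We use Zariski's Jacobian criterion ([M] theorem 30.5). Independence means that $\det(D_a\bar F_b)$ is nonzero at the point, for some derivations $D_a$. Each $D_a$ is either a partial derivative or, in characteristic $p$, a derivation of $\kappa^*$ applied to the coefficients.

Choose a maximal $p$-independent subset of the coefficients. The other coefficients are polynomials in it over $(\kappa^*)^p$. Both properties hold for almost all $i$. So on the coefficients, each $D_a$ agrees with an ultraproduct of derivations of the $\kappa_i$. The determinant is thus nonzero for almost all $i$. $\square$

Let $B$ be a pair which is a domain with support zero, and let $E$ be its quotient field. Call a chart $f$ of $B$ *full* if every element of $E^\times$ can be written $gu/u'$, with $g\in G_f$ and with $u,u'\in S_f$ of value zero. Any chart containing a full chart is full.

For a full chart we have $v(G_f)=\Gamma_E$, and the local ring of $\bar B_f$ at $\mathfrak q$ is $\kappa_E$. So $e(f)\leq\mathrm{tr.deg}(E/k)$.

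**II.6 PROPOSITION.** *Assume that $k$ is defectless and that $E/k$ is Abhyankar. Then every finite subset of $E^h$ lies in a field $E_1\subseteq E^h$ with the following property: $E_1$ is the quotient field of a domain which has a full chart and is obtained from $B$ by steps (a) and (c) of cost zero.*

*Proof.* Let $t$ be a transcendence basis of $E/k$ made of elements with rationally independent values modulo $\Gamma_k$, and of units with algebraically independent residues over $\kappa$. Put $F:=k(t)$. The value of a polynomial in $t$ is the least value of its terms. So $t$ is a full chart of $k[t]$.

By **I.3**(a), $E^h/F^h$ has an orthogonal basis $(e_j)$. It can be chosen in $E$, since $E^h/E$ is immediate.

Take $F(\theta)$ as in (1.1), large enough to contain the coordinates in this basis of the products $e_je_l$, of generators of $B$, and of the given finite subset. Then
$$
E_1:=E(\theta)=\bigoplus_j F(\theta)e_j .
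$$
Adjoining $\theta$ has cost zero. By (1.1) and orthogonality, any chart containing $t$, $\theta$ and the $e_j$ is full. $\square$

**II.7 COROLLARY.** *Keep the assumptions of* **II.6**, *and let $B\to A$ be a map of pairs. Suppose that the pair $A\otimes_BE^h$ over $E^h$ has an enlargement with a chart $f$ containing $\Sigma$.*

*Then the pair $A$ over $k$ has an enlargement with the same cost and the same Gauss variables, and a chart containing $\Sigma$ such that*
$$
e\leq e(f)+\mathrm{tr.deg}(E/k).
$$

*Proof.* The steps, the chart and $c(f)$ independent relations are defined over some field $E_1$ as in **II.6**. Since $E^h/E_1$ is immediate, (2.1) shows that $e(f)$ does not increase when it is computed over $E_1$.

The steps spread out over a finitely generated domain $B_1$ with quotient field $E_1$ and with a full chart $f_0$. We may arrange that $(f_0,f)$ is a chart over $k$.

By fullness, $S_f$ and $I_f$ are obtained from $S_{(f_0,f)}$ and $I_{(f_0,f)}$ by inverting the elements of $S_{f_0}$ of value zero. So the two local rings at $\mathfrak q$ coincide. The rank and the residual transcendence degree together increase by $\mathrm{tr.deg}(E/k)$. $\square$

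The next proposition is uniformization with no control on the extension. We prove it because we need it in the language of charts.

**II.8 PROPOSITION.** *Assume that $k$ is defectless. Then every pair $A$ has an alteration with a chart containing $\Sigma$ such that $e\leq\mathrm{ed}(A,\mathfrak p)$.*

*Proof.* After localization, $\mathfrak p$ is generated by $\mathrm{emb.dim}\,A_{\mathfrak p}$ elements. By **II.3**, we may therefore assume that $A$ is a domain and $\mathfrak p=0$. We argue by induction on $s=s(\lambda/k)$. The case $s=0$ is **II.6**.

Let $s>0$. Choose a finitely generated subextension $E$ with $\mathrm{tr.deg}(\lambda/E)=1$ and $s(E/k)=s-1$. Extend $v$ to an algebraic closure of $\lambda$. Then $\lambda\bar E/\bar E$ is immediate.

By **I.3**(b), we have $\lambda\subseteq E_1(y,\theta)$, where $E_1/E$ is finite and $(g,\theta)$ satisfies (1.1) over $E_1(y)$. Replacing $A$ with an alteration, we may assume that $\lambda=E_1(y,\theta)$. We may also assume that $A$ contains $y$, $\theta$ and a finitely generated algebra $B$ with quotient field $E_1$, and that $\Sigma$ generates $A$.

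For each $\sigma\in\Sigma$, write
$$
\sigma\,Q(\theta)=\rho\,P(\theta),\qquad \rho\in E_1(y)^\times,\quad P,Q\in\mathcal O_{E_1(y)}[X],\quad v(P(\theta))=v(Q(\theta))=0 .
$$
Consider the elements $\rho$ and the nonzero coefficients of $g$, $P$, $Q$. Their numerators and denominators form a finite set of polynomials in $B[y]$.

The set $v(y-\bar E)$ has no largest element. So there is $a\in\bar E$ such that $v(y-a)>v(y-\alpha)$ for every root $\alpha$ of these polynomials. Choose $b\in\bar E$ such that $z:=(y-a)/b$ has value zero. Each of the polynomials then has the form
$$
c\prod_j(1+m_jz),\qquad c,m_j\in\bar E^\times,\quad v(m_j)>0 .
$$

Replace $B$ with an alteration containing $a$, $b^{\pm1}$ and all the $c$, $m_j$, and base change $A$ accordingly. By induction, $B$ has an alteration $B'$ with a chart $h$ which contains the $c$, $m_j$ and satisfies $e(h)\leq\mathrm{tr.deg}(E/k)$. The valuation of $B'$ is induced by a map to $\bar E$.

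On $A\otimes_BB'$, consider the family
$$
f:=\big(h,\ z,\ 1+m_jz,\ \theta,\ P(\theta),\ Q(\theta)\big).
$$
The group $G_f$ contains $\Sigma$. So $f$ is a chart, and we may add $\Sigma$ to it. We have $r(f)=r(h)$, and the elements $1+m_jz$ reduce to $1$. Thus $\bar A_f$ is a quotient of a localization of $\bar B'_h[z][X]/(\bar g)$. This ring is étale over $\bar B'_h[z]$ at the center. Hence $e(f)\leq e(h)+1$. $\square$

## III MAKING THE COST SMALL

**III.1 THEOREM.** *Let $k$ be a henselian defectless field with a nontrivial real valuation. Let $A$ be a pair over $k$ whose valuation is real, and assume that $A$ is smooth of dimension $n$ at $\mathfrak p$.*

*For every $\Sigma$ and every $\varepsilon>0$, there is an enlargement of cost less than $\varepsilon$, with $m\leq s(\lambda/k)$ Gauss variables, which has a chart containing $\Sigma$ such that $e\leq n+m$.*

*Proof.* We argue by induction on $s=s(\lambda/k)$, for all $k$ and $A$ at once. If $s=0$, apply **II.6** to $A/\mathfrak p$ and then **II.3**.

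Let $s>0$. Choose $t_1,\dots,t_r\in A$ whose images form a transcendence basis of a maximal Abhyankar subextension, of the kind used in the proof of **II.6**. By adding small multiples of étale coordinates, we may assume that the $dt_j$ are linearly independent at $\mathfrak p$. Then $A$ is smooth over $k[t]$ at $\mathfrak p$.

By **II.7** and **I.3**(a), we may replace $k$ with $k(t)^h$. So we assume from now on that $\lambda\bar k/\bar k$ is immediate and that $s=\mathrm{tr.deg}(\lambda/k)$.

Choose $Y\in A$ whose image in $\lambda$ is transcendental over $k$, with $dY\neq0$ at $\mathfrak p$. Put
$$
\gamma:=\sup_{\alpha\in\bar k}v(Y-\alpha)\in\mathbb R\cup\{\infty\}.
$$
This supremum is not attained.

*Step 1: new ground fields.* If $\Gamma_k$ is dense, put $k'_i:=k$. Otherwise, let $k'_i$ be obtained by adjoining a root of a uniformizer, of order at least $i$ and invertible in $\kappa$. This has cost zero.

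Choose $b_i\in k'_i$ such that $\gamma_i:=v(b_i)<\gamma$ and $\gamma_i\to\gamma$. Adjoin a Gauss variable $U$ and put
$$
Y_i:=Y-b_iU,\qquad k_i:=k_i'(Y_i)^h .
$$
If $v(Y-\alpha)>\gamma_i$, then $(Y_i-\alpha)/b_i$ has the same residue as $-U$. So $k_i'(Y_i)/k$ is Abhyankar, and $k_i$ is defectless.

By **II.7**, it is enough to prove the following for one index $i$: the pair
$$
A_i:=(A\otimes_kk_i)[U^{\pm1}]/(b_iU-Y+Y_i)
$$
over $k_i$ has an enlargement of cost less than $\varepsilon$, with $m'\leq s-1$ Gauss variables, and a chart containing $\Sigma$ and $U$ such that $e\leq n+m'$.

*Step 2: an estimate.* Suppose that $\gamma<\infty$. We claim that $v(Y-\beta)\leq\gamma$ for every $\beta$ algebraic over $k_i$.

Otherwise, $v(\beta-\alpha)=v(Y-\alpha)$ for all $\alpha\in\bar k$, and these values have no maximum. Then $\bar k(\beta)/\bar k$ is immediate and transcendental. This is impossible inside the Abhyankar extension $\bar k_i/\bar k$.

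It follows that, for every $\zeta\in\bar k_i$,
$$
\min(0,v(\zeta))\leq v(U-\zeta)\leq\min(0,v(\zeta))+\gamma-\gamma_i .
$$
Factoring $P=\sum c_jX^j\in k_i[X]$ into linear factors, we get
$$
\min_jv(c_j)\ \leq\ v(P(U))\ \leq\ \min_jv(c_j)+(\gamma-\gamma_i)\deg P . \tag{3.1}
$$

*Step 3: the three layers.* Fix a nonprincipal ultrafilter, and form the pair $(A^*,v^*)$ over $k^*$ as in **II.5**. Its values lie in an ultrapower of $\mathbb R$. Let $w_0$ be $v^*$ modulo the infinitesimal values, and let $w_1$ be $v^*$ modulo the bounded values.

Let $k^\sharp$ be the residue field of $(k^*,w_1)$. It contains $k$, and $w_0$ induces a real valuation on it.

Let $k^\flat$ be the residue field of $(k^*,w_0)$, with the valuation induced by $v^*$. This valuation is nontrivial, because the groups $\Gamma_{k_i}$ contain positive elements tending to zero. For the same reason, $k^*$ has elements of every real $w_0$-value.

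By **I.4**, both $k^\sharp$ and $k^\flat$ are henselian and defectless.

*Step 4: the infinite and real layers.* Take a chart of $A$ containing $\Sigma$, invert its elements in $A$, and add $U$ to it. This gives a chart of $(A^*,w_1)$ whose elements all have value zero. Its ring $\bar A$ is a quotient of
$$
B:=(A\otimes_kk^\sharp)[U^{\pm1}]/(b^\sharp U-Y+Y^\sharp),
$$
where $b^\sharp$ and $Y^\sharp$ are the residues of the sequences $(b_i)$ and $(Y_i)$. Thus $B$ is a real pair over $k^\sharp$. There are two cases.

*Case 1: $\gamma<\infty$.* Here $b^\sharp\neq0$. So $B$ is smooth of dimension $n$ at its support, whose residue field is $\lambda k^\sharp$. By (3.1), $U$ is a Gauss variable over $k^\sharp$. Since $k^\sharp(U)=k^\sharp(Y)$, we get
$$
s(\lambda k^\sharp/k^\sharp)\leq\mathrm{tr.deg}(\lambda/k(Y))=s-1 .
$$
We apply the induction hypothesis to $B$.

*Case 2: $\gamma=\infty$.* Here $b^\sharp=0$. So $B=B_0[U^{\pm1}]$, where $B_0:=(A\otimes_kk^\sharp)/(Y-Y^\sharp)$. Since $dY\neq0$, the algebra $B_0$ is smooth of dimension $n-1$ at its support. The residue field there has transcendence degree at most $s-1$. We apply the induction hypothesis to $B_0$, and then (2.2).

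In both cases, $B$ has an enlargement of cost less than $\varepsilon/2$, with $m'\leq s-1$ Gauss variables. It has a chart which contains the elements chosen above and satisfies $e\leq n+m'$.

By **II.4**, applied to $w_0$ and its coarsening $w_1$, we obtain an enlargement $A'$ of $(A^*,w_0)$ with the same cost. It has a chart $f$, containing $\Sigma$ and $U$, such that
$$
r_{w_0}(f)+\mathrm{ed}(\bar A'_f,\mathfrak q)\leq n+m'. \tag{3.2}
$$
We extend $v^*$ to $A'$ so that it refines $w_0$ and the new variables remain Gauss variables.

*Step 5: the infinitesimal layer.* Now $\bar A'_f$ is a pair over $k^\flat$. By **II.8**, it has an alteration with a chart $h$ which contains the basic units of $f$ and satisfies $e(h)\leq\mathrm{ed}(\bar A'_f,\mathfrak q)$.

Lift this alteration by **II.4**, applied to $v^*$ and $w_0$. Its steps (c) have infinitesimal cost. If it has steps (d), then $w_0(p)>0$. Their number is finite and already fixed. So we can choose $c\in k^*$ with $0<w_0(c)<w_0(p)$ such that their total cost has standard part less than $\varepsilon/2$.

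By (3.2), we get an enlargement of $(A^*,v^*)$ of cost less than $\varepsilon$, with a chart containing $\Sigma$ and $U$ such that $e\leq n+m'$. By **II.5**, the same holds for $A_i$ for almost all $i$. This is what step 1 required. $\square$

## IV LOCAL G-RINGS

We return to the notation of the introduction. Let $\Sigma\subset A\setminus\{0\}$ be finite. A regular model is *adapted* to $\Sigma$ if it has an r.s.p. in which each element of $\Sigma$ is a monomial times a unit. We use the same terms for finitely generated valued extensions of $K$.

We first show how to remove a Gauss variable.

**IV.1 LEMMA.** *Assume that $\kappa_K$ is algebraic over $\kappa:=A/\mathfrak m$, and let $0\neq c\in\mathfrak m$. Let $U$ be a Gauss variable over $K$, and let $L/K(U)$ be a finite separable extension with*
$$
\delta(L/K(U))+v(c)<\varepsilon .
$$
*If $L$ has a regular model which is adapted to $\Sigma$ and contains $U$, then some finite separable $K'/K$ with $\delta(K'/K)<\varepsilon$ has a regular model adapted to $\Sigma$.*

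*Proof.* Write the model as $C_{\mathfrak q}$, where $C$ is a finitely generated $A$-algebra containing $U$. Let $t$ be its r.s.p. After localizing $C$, we may assume that $\mathfrak q=(t)$, that the monomial expressions hold in $C$, and that $C/\mathfrak q$ is a regular curve over $\kappa$.

The function field of this curve has a nonzero $\kappa$-derivation $D$, and it is generated by its transcendental elements. So, localizing again, we find $Z_0\in C$ with transcendental residue such that $D$ preserves $C/\mathfrak q$ and $D\bar Z_0$ is a unit.

At least one of the elements $Z=Z_0$ and $Z=Z_0+cU$ satisfies $v(dZ/dU)\leq v(c)$. For this choice, $L/K(Z)$ is separable, and **I.2** gives $\delta(L/K(Z))<\varepsilon$.

By weak approximation, there is $x\in L$ with the following properties. If $\gamma:=v(x)$ and $\tau:=v(\mathrm{Tr}_{L/K(Z)}x)$, then $0\leq\tau-\gamma<\varepsilon$. Moreover, $x$ has value greater than $\tau$ for all other extensions to $L$ of the valuation of $K(Z)$.

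Choose $0\ne h\in K[Z]$ such that $C':=(C\otimes_AK)[1/h]$ contains $x$ and is finite étale over $K[Z,1/h]$. Let $\Omega\supseteq K(Z)$ be an algebraically closed valued field. For $\zeta\in\Omega$ with $h(\zeta)\neq0$, consider the $K$-homomorphisms $\varphi:C'\to\Omega$ with $\varphi(Z)=\zeta$, and the following conditions:

(i) $v(\sum_\varphi\varphi(x))=\tau$, and $v(\varphi(x))\geq\gamma$ for all $\varphi$;

(ii) if $v(\varphi(x))\leq\tau$, then $\varphi(C)\subseteq\mathcal O_\Omega$ and $v(\varphi(t_j))>0$ for all $j$.

These conditions hold for $\zeta=Z$. By quantifier elimination for algebraically closed valued fields [R], they depend only on the values of finitely many polynomials in $\zeta$ over $K$. So they hold for every unit $\zeta$ whose residue avoids a certain finite set.

Take such a $\zeta$ which is a root of a monic polynomial $q\in A[X]$ with irreducible separable reduction. Then $\delta(K(\zeta)/K)=0$.

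Group the maps $\varphi$ into conjugacy classes over $K(\zeta)^h$. The sum of the $\varphi(x)$ over a class is a local trace. By (i), one of these traces has value at most $\tau$. For $\varphi$ in this class, put $K':=\varphi(C')$. Then $\delta(K'/K)\leq\tau-\gamma<\varepsilon$, and $v(\varphi(x))\leq\tau$.

By (ii), $v\circ\varphi$ has a center $\mathfrak n$ on $C$, and $\mathfrak n$ contains $\mathfrak q$ and $q(Z)$. Since $Dq(\bar Z)$ is a unit at $\mathfrak n$, the element $q(\bar Z)$ is a uniformizer of the curve there. So $(t,q(Z))$ generates $\mathfrak nC_{\mathfrak n}$. Since $\dim C_{\mathfrak n}>\dim C_{\mathfrak q}$, it is an r.s.p.

Thus $R':=C_{\mathfrak n}/(q(Z))$ is regular with r.s.p. $t$. The ring $R'\otimes_AK$ is nonzero and zero dimensional, so it is the quotient field of $R'$. Hence $\varphi$ identifies $R'$ with a regular model of $K'$. $\square$

**IV.2 THEOREM.** *Let $A$ be a Noetherian local domain which is a G-ring, and let $v$ be a real valuation of its quotient field $K$ which dominates $A$. Let $\Sigma\subset A\setminus\{0\}$ be finite, and let $\varepsilon>0$.*

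*Then there exist a finite separable extension $K'/K$ and an extension of $v$ to $K'$ such that $\delta(K'/K)<\varepsilon$ and $K'$ has a regular model adapted to $\Sigma$.*

*Proof.* We may assume that $A$ is not a field.

*Step 1: reductions.* If $\Gamma_K$ is discrete, we first make a tame extension. In all cases we then have an element $c$ with
$$
0<v(c)<\varepsilon/(2\dim A).
$$
Adjoin to $A$ this element, and lifts of a transcendence basis of $\kappa_K$ over $A/\mathfrak m$. That basis is finite by Abhyankar's inequality. Then normalize and localize at the center of $v$. Local G-rings are quasi-excellent ([EGAIV] 7.8.3), so the new ring is again a G-ring essentially of finite type over $A$. Its dimension is not larger.

Thus we may assume that $A$ is normal, that $c\in A$, and that $\kappa_K$ is algebraic over $\kappa=A/\mathfrak m$. Then $\hat A$ is a normal domain, and $A$ is excellent.

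We may further replace $A$ with its henselization, which is excellent ([EGAIV] 18.7.6) and embeds in $\mathcal O_{\hat K}$. Indeed, a regular model over the henselization descends to an étale neighborhood, together with its r.s.p. and the monomial expressions. The completed fields are unchanged.

Let $d:=\dim A$, and let $\mathfrak p$ be the kernel of $\hat A\to\mathcal O_{\hat K}$. We have $\mathfrak p\cap A=0$. Since $A$ is a G-ring, $\hat A_{\mathfrak p}$ is regular.

*Step 2: equations.* There is a complete discrete valuation ring $V$, with uniformizer $\pi$ and residue field $\kappa$, such that $\hat A/\mathfrak p$ is finite and generically étale over a power series ring $V[[X_1,\dots,X_a]]$. In characteristic zero this is Cohen's theorem. In characteristic $p$ it is the Cohen–Gabber theorem ([GO] theorem 7.1). Lift $V$ and the $X_j$ to $\hat A$.

Complete the $X_j$ to generators $X_1,\dots,X_N$ of $\mathfrak m\hat A$, none of them in $\mathfrak p$. Write $\hat A=V[[X]]/J$, and let $\mathfrak P$ be the preimage of $\mathfrak p$. It has height $N-a$.

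Each $X_j$ with $j>a$ satisfies a separable equation modulo $\mathfrak P$ over $V[[X_1,\dots,X_a]]$. So the partial derivatives define an injective map on the cotangent space at $\mathfrak P$.

Since $\hat A_{\mathfrak p}$ is regular, $J$ therefore contains a system $F$ of $N+1-d$ series having a maximal Jacobian minor $\Delta\notin\mathfrak P$. Let $X'$ denote the $d-1$ variables which are not used in this minor.

*Step 3: an algebraic pair.* Let $\xi$ be the image of $X$ in $\mathcal O_{\hat K}$. Lift the elements $\sigma\in\Sigma$ to $V[[X]]$. Fix a power $\varpi$ of $\pi$ whose value exceeds those of $\Delta$, of the $\sigma$ and of the $\xi_j$.

Let $F^1$ and $\sigma^1$ be the truncations of $F$ and $\sigma$ modulo $(X)^M$, and let $\Delta^1$ be the corresponding minor of $F^1$. Take $M$ large, in particular with $M\min v(\xi_j)>2v(\varpi)$. Newton's lemma gives $\eta\in\mathcal O_{\hat K}^N$ such that
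$$
F^1(\eta)=0,\qquad \eta'=\xi',\qquad v(\eta_j-\xi_j)>v(\varpi).
$$
The elements $\eta_j$, $\Delta^1(\eta)$, $\sigma^1(\eta)$ have the same values as $\xi_j$, $\Delta$, $\sigma$ respectively.

Let $k:=V[1/\pi]$, which is henselian and defectless. The point $\eta$ makes $k[Y]/(F^1(Y))$ a real pair. It is étale over $k[Y']$ at its support.

By **III.1**, this pair has an enlargement $A'$ of cost less than $\varepsilon/2$, with Gauss variables $U=(U_1,\dots,U_m)$, $m\leq d-1$. It has a chart $f$ containing $U$, the $Y_j$, $\Delta^1(Y)$ and the $\sigma^1(Y)$, such that
$$
e(f)\leq d-1+m. \tag{4.1}
$$
Perform the same steps over $\hat K$, and complete. We get a map $A'_f\to L$, where $L$ is a finite separable extension of $\widehat{K(U)}$. By **I.1**, we have $\delta(L/\widehat{K(U)})<\varepsilon/2$.

*Step 4: a model over $\hat A$.* Let $T:=\hat A\otimes_{V[X']}A'_f$, where $X'$ maps to $Y'$. We have a map $\varphi:T\to L$, and $T$ is étale over $\hat A[U]$ at $\ker\varphi$.

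Put $u:=(X-Y)/\varpi$, and let $S\subseteq T$ be the subring generated by $\hat A$, $S_f$ and $u$. Then $\varphi(S)\subseteq\mathcal O_L$.

We have $X_j=Y_j(1+(\varpi/Y_j)u_j)$. So $\mathfrak m\subseteq I_fS$ and $(X)^M\subseteq\varpi^2S$. Since $F(X)=0$ in $\hat A$, it follows that $F^1(Y+\varpi u)\in\varpi^2S$. Taylor's formula and Cramer's rule then give $\Delta^1(Y)u\subseteq\varpi S$. Also $\sigma-\sigma^1(Y)\in\varpi S$. Therefore
$$
\mathfrak m\subseteq I_fS,\qquad u_j\in I_fS,\qquad \sigma\in\sigma^1(Y)(1+I_fS). \tag{4.2}
$$

Consider the identities (4.2), together with generators for the relations of $f$. They involve only finitely many elements of $G_f$ of positive value. We add $\pi$ and the $\sigma^1(Y)$ to this list.

The group $v(G_f)\subset\mathbb R$ is free of rank $1+r(f)$. By Perron's algorithm [Z], it has a basis of positive elements such that the values of the listed elements have nonnegative coordinates. Lift this basis to a family $x$ in $G_f$. With $z$ the basic units of $f$, put
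$$
C:=\hat A[x,z^{\pm1},u]\subseteq T .
$$
Then $C[1/x]=T$, and $C/(x)$ is a quotient of $\bar A'_f$. At the center of $v\circ\varphi$, each $\sigma$ is a unit times a monomial in $x$.

The residue field at this center has transcendence degree $m$ over $\kappa$. So the maximal ideal there is generated by $x$ and a further family $y$, with at most
$$
1+r(f)+\mathrm{emb.dim}\,(\bar A'_f)_{\mathfrak q}=1+e(f)-m\leq d
$$
elements in all, by (4.1).

*Step 5: back to $A$.* Write $C=\hat A[U,W]/(H_1,\dots,H_\ell)$, with $W=(W_1,\dots,W_n)$. We include $x$ and $y$ among the $W_j$. For each $\sigma$, we include among the $H_j$ an equation $\sigma=W_\sigma x^\alpha$, where $\varphi(W_\sigma)$ is a unit.

By étaleness, we may assume that the Jacobian determinant of $H_1,\dots,H_n$ with respect to $W$ is nonzero at $\varphi$. There is also a polynomial $h$ with $\varphi(h)\neq0$ and there are identities
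$$
hH_j=\sum_{i\leq n}Q_{ji}H_i,\qquad 1\leq j\leq\ell .
$$

The excellent henselian ring $A$ has the Artin approximation property [P]. So we can replace $H$, $h$, $Q$ with polynomials over $A$ which are congruent to them modulo a high power of $\mathfrak m$ and satisfy the same identities. We leave the equations $\sigma=W_\sigma x^\alpha$ unchanged.

By Newton's lemma, the new equations $H_1=\dots=H_n=0$ have a solution $W'\in\mathcal O_L^n$ close to $\varphi(W)$. It is separable algebraic over $K(U)$. The new $h$ does not vanish at $W'$, so all the new $H_j$ do.

Let $R$ be the local ring of $A[U,W']$ at the center of $v$. The old and new presentations agree modulo $\mathfrak m^2$ and have the same center. So the maximal ideal of $R$ is generated by the images of $x$ and $y$, which number at most $d$. By the dimension formula, $\dim R=d+m-m=d$.

Hence $R$ is a regular model of $K(U,W')$, adapted to $\Sigma$. Since $K(U,W')\subseteq L$, lemma **I.1**(a) gives $\delta(K(U,W')/K(U))<\varepsilon/2$.

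*Step 6: removing the variables.* Apply **IV.1** to the local rings $A[U_1,\dots,U_j]_{(\mathfrak m)}$, successively for $j=m-1,\dots,0$. We obtain $K'$ and its model, with
$$
\delta(K'/K)<\varepsilon/2+m\,v(c)<\varepsilon . \qquad\square
$$

**IV.3 COROLLARY.** *Let $A$, $v$ and $\varepsilon$ be as in theorem* **IV.2**.

*(a) The field $K'$ of the theorem satisfies $\delta(MK'/K')>\delta(M/K)-\varepsilon$ for every finite separable valued extension $M/K$.*

*(b) Assume that $K$ is countable, for instance that $A$ is a local ring of a scheme of finite type over $\mathbb Z$. Then $K$ has a separable algebraic extension $K_\infty$ such that all its finite subextensions have $\delta<\varepsilon$ and $\mathcal O_{K_\infty}$ is an increasing union of regular local rings essentially of finite type over $A$.*

*Proof.* By **I.1**(a), we have $\delta(MK'/K')+\delta(K'/K)=\delta(MK'/K)\geq\delta(M/K)$. This proves (a).

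For (b), start with $K_0=K$ and $R_0=A$. Enumerate each valuation ring as soon as it is constructed. Adjoin to $R_n$ the first $n$ elements of each of $\mathcal O_{K_0},\dots,\mathcal O_{K_n}$, and localize at the center of $v$. Applying the theorem with $\varepsilon/2^{n+1}$ gives $K_{n+1}$ and $R_{n+1}$. Take $K_\infty:=\bigcup K_n$. $\square$

The following example shows the mechanism of step 5 in the proof of **III.1**.

**IV.4 EXAMPLE.** *Let $\ell>1$ be prime to $p$. Let $K:=\mathbb Q(c,t)$, where $c^\ell=p$, the valuation is $p$-adic with $v(p)=1$, and $t$ is a Gauss variable. Let*
$$
\theta_0^p=t,\qquad \theta_1^p-c\,\theta_1=t .
$$

Both $K(\theta_0)$ and $K(\theta_1)$ have degree $p$ over $K$, and both have residue field $\mathbb F_p(\bar t^{1/p})$. So the valuation ring of $K(\theta_i)$ is $\mathcal O_K[\theta_i]$, the ramification index is one, and $\delta$ is the value of the derivative of the equation:
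$$
\delta(K(\theta_0)/K)=1,\qquad \delta(K(\theta_1)/K)=1/\ell .
$$
The same residual extension can thus be realized with a different that tends to zero. The induction in **III.1** confines every use of a wild alteration to a residue field of this kind, the one which carries the infinitesimal layer. The valuation of that layer need not be Abhyankar, and this is why the argument does not give $\delta=0$.

## BIBLIOGRAPHY

[AK] ANSCOMBE Sylvy, KUHLMANN Franz-Viktor, Notes on extremal and tame valued fields, *J. Symb. Log.* **81** (2016), 400–416.

[CP1] COSSART Vincent, PILTANT Olivier, Characteristic polyhedra of singularities without completion, *Math. Ann.* **361** (2015), 157–167; arXiv:1203.2484.

[CP2] COSSART Vincent, PILTANT Olivier, Resolution of singularities of arithmetical threefolds, *J. Algebra* **529** (2019), 268–535.

[dJ] DE JONG Aise Johan, Smoothness, semi-stability and alterations, *Publ. Math. I.H.E.S.* **83** (1996), 51–93.

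[EGAIV] GROTHENDIECK Alexander, DIEUDONNÉ Jean, Éléments de géométrie algébrique IV, *Publ. Math. I.H.E.S.* **24** (1965) and **32** (1967).

[GO] GABBER Ofer, ORGOGOZO Fabrice, Sur la $p$-dimension des corps, *Invent. Math.* **174** (2008), 47–80.

[H] HIRONAKA Heisuke, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, *Ann. of Math.* **79** (1964), 109–326.

[ILO] ILLUSIE Luc, LASZLO Yves, ORGOGOZO Fabrice (eds.), Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents, *Astérisque* **363–364** (2014).

[JK] JAHNKE Franziska, KARTAS Konstantinos, Beyond the Fontaine–Wintenberger theorem, *J. Amer. Math. Soc.* (2025).

[Ka] KATO Kazuya, Toric singularities, *Amer. J. Math.* **116** (1994), 1073–1099.

[KK] KNAF Hagen, KUHLMANN Franz-Viktor, Every place admits local uniformization in a finite extension of the function field, *Adv. Math.* **221** (2009), 428–453.

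[K1] KUHLMANN Franz-Viktor, Elimination of ramification I: the generalized stability theorem, *Trans. Amer. Math. Soc.* **362** (2010), 5697–5727.

[K2] KUHLMANN Franz-Viktor, Elimination of ramification II: henselian rationality, *Israel J. Math.* **234** (2019), 927–958.

[M] MATSUMURA Hideyuki, Commutative ring theory, *Cambridge Studies in Advanced Mathematics* **8**, Cambridge Univ. Press (1986).

[NS] NOVACOSKI Josnei, SPIVAKOVSKY Mark, Reduction of local uniformization to the rank one case, in *Valuation theory in interaction*, Eur. Math. Soc. (2014), 404–431.

[P] POPESCU Dorin, General Néron desingularization and approximation, *Nagoya Math. J.* **104** (1986), 85–115.

[PS] PERRY Alexander, SCHREIEDER Stefan, Resolution of singularities in large characteristic, in *Report on the first Jane Street Math+AI Workshop*, arXiv:2612.50916.

[R] ROBINSON Abraham, Complete theories, North-Holland (1956).

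[T1] TEMKIN Michael, Inseparable local uniformization, *J. Algebra* **373** (2013), 65–119.

[T2] TEMKIN Michael, Tame distillation and desingularization by $p$-alterations, *Ann. of Math.* **186** (2017), 97–126.

[Te] TEISSIER Bernard, Valuations, deformations, and toric geometry, *Fields Inst. Commun.* **33** (2003), 361–459.

[Z] ZARISKI Oscar, Local uniformization on algebraic varieties, *Ann. of Math.* **41** (1940), 852–896.
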